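# Periodic billiard trajectories and Weyl's two-term law for curved domains in dimension three and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the periodic billiard trajectories have measure zero in every smooth bounded open subset of $\mathbb R^n$, $n\ge3$, whose boundary is almost nowhere ruled. This proves Ivrii's conjecture, and with it Weyl's conjecture on the boundary term in the eigenvalue asymptotics, for every smooth convex body of positive curvature in these dimensions. For $n\ge4$ it proves them for every smooth domain whose Gauss curvature is nonzero almost everywhere. Neither genericity nor analyticity is assumed.

*Mathematics Subject Classification:* 35P20, 37C83, 12H05, 14M15.

*Key words:* Weyl's conjecture; Ivrii's conjecture; spectral asymptotics; line complex; differential field.

Weyl [W13] conjectured that the second term in the eigenvalue asymptotics of the Laplacian on a bounded domain is given by the area of the boundary. For resolvent differences an analogous statement is known. Grubb [G11] showed, by a Kreĭn resolvent formula, that the singular values of the difference between a mixed and a Dirichlet resolvent determine the area of the Neumann part. For the eigenvalues of the boundary problem itself her paper gives a remainder estimate (Cor. 3.2 there), and the obstacle to a second term is present already for the Dirichlet problem. Ivrii [I80] obtained the second term under the hypothesis that the periodic billiard trajectories have measure zero. He conjectured that this holds in every smooth Euclidean domain.

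The hypothesis has been verified for convex analytic domains by Vassiliev [V84], see also [SV97], and for generic domains by Petkov and Stojanov [PS88]. For arbitrary smooth domains the published results concern short periods. Period three is treated by Rychlik [R89] and, in all dimensions, by Vorobets [V94]; period four is treated in the plane by Glutsyuk and Kudryashov [GK12]. Complex and algebraic versions of the planar problem are studied by Glutsyuk [Gl14, Gl17] and Weinreich [W24], and a survey is found in Fierobe [F21]. By a result of Callis [C22], a return map can agree with the identity to any prescribed finite order.

In this paper we treat all periods at once in dimension $n\ge3$. As in the works of Glutsyuk, the reflections are continued into the complex domain. A line then meets a mirror in several points, and a turn of the line around a tangent position interchanges two of them. We show that this interchange can be made at the first mirror of a trajectory without disturbing the later reflections. Hence the first point of reflection cannot be computed from the later ones, as it could if the neighboring trajectories were all closed.

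The full conjecture is not settled here. The proof does not cover $n=2$, nor boundaries with curved ruled parts of positive measure, such as pieces of cylinders.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge3$, be bounded and open with $C^\infty$ boundary $\Sigma$. Let $h$ be the second fundamental form of $\Sigma$. A line $x+t\xi$ has *contact of order at least three* at $x$ if its distance to $\Sigma$ is $O(t^4)$. We assume:

**(H)** *At almost every point of $\Sigma$, either $h=0$, or $h$ is nondegenerate and, in case $n=3$, no real line has contact of order at least three.*

**Theorem A.** *Under* (H), *the initial data of periodic billiard trajectories have measure zero in $\Omega\times S^{n-1}$. This holds in particular when $\Omega$ is convex with Gauss curvature positive almost everywhere, and when $n\ge4$ and the Gauss curvature is nonzero almost everywhere.*

If (H) fails, there is a set of positive measure in $\Sigma$ at whose points a real line has contact of infinite order; see Remark 6.2.

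Now write $\Sigma=\Sigma_+\cup\Sigma_-$, where $\Sigma_\pm$ are disjoint, possibly empty, unions of components. Consider $-\Delta+a_0(x)$ with the Dirichlet condition on $\Sigma_-$ and a Neumann or Robin condition on $\Sigma_+$, all coefficients being smooth and real. Let $N(\lambda)$ be the number of eigenvalues below $\lambda$, and let $\omega_n$ be the volume of the unit ball in $\mathbb R^n$.

**Theorem B.** *Under* (H), *for $\lambda\to\infty$,*
$$
N(\lambda)=\frac{\omega_n|\Omega|}{(2\pi)^n}\lambda^{n/2}+\frac{\omega_{n-1}(|\Sigma_+|-|\Sigma_-|)}{4(2\pi)^{n-1}}\lambda^{(n-1)/2}+o(\lambda^{(n-1)/2}).\tag{1.1}
$$

Section 2 attaches a field to each reflection and states an independence theorem for these fields, Theorem 2.4. Section 3 contains two local calculations. The independence theorem is proved in Section 4 when the two end mirrors are algebraic, and in Section 5 when they are transcendental. Theorems A and B are deduced in Section 6.

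## 2. Preliminaries

### 2.1 Mirrors

Set $m=n-1$. The scalar product is extended bilinearly to complex vectors. A hyperplane $u_0+u_1x_1+\dots+u_nx_n=0$ is *isotropic* if $J(u):=u_1^2+\dots+u_n^2$ vanishes. The dual of a hypersurface $S$ is denoted $S^*$, and $x^\perp$ is the set of hyperplanes through $x$. Two smooth quadrics are *confocal* if their dual equations are proportional modulo $J$.

Let $\Gamma$ be a real formal hypersurface, written as a graph $x=(z,f(z))$ with a formal power series $f$ in $m$ variables. Let $\nu$ be its unit normal, and write $d\nu=W\,dx$ and $h(\xi)=\xi\cdot W\xi$. The generator $X$ of the geodesic flow is a derivation on polynomials in the tangent vector $\xi$. The cubic form $Xh$ agrees, modulo $h$ and up to a factor, with the third differential of $f$.

**Definition 2.1.** A *mirror* is such a germ with $\det W\ne0$ which either lies in a quadric, or for which $h$ and $Xh$ have no common factor as polynomials in $\xi$.

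Let $F_\Gamma$ be the field generated over $\mathbb C$ by $z$ and all $\partial^\alpha f$. It carries the derivations $\partial_z$, and its field of constants is $\mathbb C$.

We call $\Gamma$ *algebraic* if $x$ satisfies a polynomial equation. We then identify $\Gamma$ with its Zariski closure in $\mathbb P^n$, whose function field is $F_\Gamma$. Otherwise $\Gamma$ is *transcendental*. In that case its tangent hyperplanes and its tangent lines are also Zariski dense. For if either family lay in an algebraic hypersurface, the point of contact would be a rational map of rank $m$ on that hypersurface, with an algebraic image.

An embedding of $F_\Gamma$ in a field $C$ gives, by Taylor's formula, a formal hypersurface over $C$. We call it a *leaf* of $\Gamma$. Its derivatives satisfy the same algebraic relations over $\mathbb C$ as those of $f$. A leaf of a transcendental mirror is not algebraic over $C$, since linear dependence of monomials in $x$ is expressed by Wronskians.

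We use some standard facts from differential algebra [K73]. A *free compositum* of two extensions of a field is the field at a minimal prime of their tensor product. Compatible derivations extend to it. It is unique when one of the extensions is regular, and algebraic independence is then the same as linear disjointness. A differential field is linearly disjoint, over its constants, from the constants of any extension.

### 2.2 The reflection and the fold

Let $\mathcal L$ be the Grassmannian of lines in $\mathbb P^n$. It has dimension $2m$, with coordinates $(p,q)$ for the line $t\mapsto(q+tp,t)$.

Let $P$ be the space of pairs $(x,\ell)$ with $x\in\Gamma\cap\ell$, and let $\pi(x,\ell)=\ell$. Its function field is $K_\Gamma=F_\Gamma(p)$, which contains $\mathbb C(\ell)$. For a direction vector $\xi$ of $\ell$ set $\eta=\xi\cdot\nu$. The Jacobian of $\pi$ vanishes simply along the *fold* $\eta=0$. Hence the derivations of $\mathbb C(\ell)$ act on $K_\Gamma$, with at most simple poles on the fold. The reflection
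$$\sigma\xi=\xi-2\eta\nu$$
is an involution of $P$ and of $K_\Gamma$.

A *regular tangent* is a pair $(x,\ell)$ where $x$ is a smooth point with a nonisotropic tangent hyperplane, and $\ell$ has intersection multiplicity exactly two at $x$. For algebraic $\Gamma$ the point $x$ may be at infinity. Near a regular tangent there is a second involution $\tau$, which keeps $\ell$ and replaces $x$ by the neighboring intersection point. This is the pair of involutions studied by Melrose [M76]. Set $T=\sigma\tau$.

**Lemma 2.2.** *At a regular tangent, $T$ has infinite order. If a germ of a subvariety of $P$, or of a conic subvariety of $T^*P$, is fixed by a power of $T$, then it is fixed by $T$.*

*Proof.* The involutions $\sigma$ and $\tau$ are distinct. Both fix the fold pointwise and have Jacobian $-1$ there. So $T\neq 1$ acts unipotently on each space of finite jets. There it is a polynomial in $T^j$, for any $j\ge1$, and therefore preserves every subspace preserved by $T^j$. Apply this to the ideal of the germ. ∎

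Let $U\supset\mathbb C$ be a field with $2m$ commuting derivations. A *vertex* on $\Gamma$ is an embedding $K_\Gamma\to U$ under which these derivations restrict to $2m$ independent $U$-linear combinations of those of $K_\Gamma$. It has a point $x$ and two lines, interchanged by $\sigma$. The tangent hyperplane is determined by differentiation of $x$.

**Lemma 2.3.** 1° *Suppose two vertices on transcendental mirrors have a common line $\ell$ and distinct points. Then their fields are linearly disjoint over $\mathbb C(\ell)$.*

2° *Let $\Gamma$ be transcendental. The valuation of $K_\Gamma$ given by the fold is trivial on $\mathbb C(\ell)$. In its completion, $K_\Gamma$ and $\tau K_\Gamma$ are linearly disjoint over $\mathbb C(\ell)$. In particular, $K_\Gamma$ is a regular extension of $\mathbb C(\ell)$.*

*Proof.* Mark the second vertex by a tilde. Since $\ell$ is a rational function of $x$ and $\tilde x$, the differentials $dz,d\tilde z$ are independent. The dual derivations $\partial_z$ preserve $F$ and annihilate $\tilde F$. So $F\otimes_{\mathbb C}\tilde F$ embeds in $U$.

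The last coordinates $t,\tilde t$ of the two points are transcendental over $\mathbb C(\ell)$. By flatness, $t-\tilde t$ is not a zero divisor in $K\otimes_{\mathbb C(\ell)}\tilde K$. When it is inverted, this ring becomes a localization of $F\otimes_{\mathbb C}\tilde F$. This proves 1°.

The fold valuation is trivial on $\mathbb C(\ell)$ because the tangent lines are dense. The involution $\tau$ acts on the completion by Taylor's formula, since it moves $z$ by $O(\eta)$. Now apply 1° to $K_\Gamma$ and $\tau K_\Gamma$. The tensor square of $K_\Gamma$ is thus a domain, which gives the regularity. ∎

### 2.3 Chains of reflections

A *chain* consists of vertices $x_1,\dots,x_k$ on mirrors $\Gamma_1,\dots,\Gamma_k$, where $x_i$ has the lines $\ell_{i-1}$ and $\ell_i$. The field of $x_i$ is denoted $K_i$, and
$$K_{i,j}=K_i\cdots K_j,\qquad K_{i+1,i}=\mathbb C(\ell_i).$$
The chain is *reduced* when two conditions hold:

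- $x_i\ne x_{i+1}$ for all $i$.
- If $\Gamma_i=\Gamma_j$ is a quadric and all mirrors in between are confocal with it, then they are all equal to it.

**Theorem 2.4.** *Consider a reduced chain.*

1° *If $\Gamma_1$ is transcendental, then $K_1$ and $K_{2,k}$ are linearly disjoint over $\mathbb C(\ell_1)$.*

2° *If $\Gamma_1$ is algebraic, then the Galois group over $K_{2,k}$ of the points of $\ell_1\cap\Gamma_1$ other than $x_2$ is the full symmetric group.*

For $k=1$, assertion 1° is empty and 2° is the uniform position theorem ([ACGH85], Ch. III). We proceed by induction. Let $k\ge2$, assume the theorem for all shorter chains, read in either direction, and set
$$E=K_{2,k-1}.\tag{2.1}$$

If exactly one of $\Gamma_1,\Gamma_k$ is algebraic, the step is immediate, since an algebraic and a regular extension of $E$ are linearly disjoint. For $k=2$ and two transcendental mirrors it is Lemma 2.3. For $k=2$ and $\Gamma_1=\Gamma_2$ algebraic, the group is a point stabilizer in the symmetric group. The remaining cases are Propositions 4.4 and 5.3.

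## 3. Reflection of covectors

A covector on $\mathcal L$, referred to a point $x$ of the line, has the form
$$\omega=a\cdot dx+b\cdot d\xi,\qquad a\cdot\xi=b\cdot\xi=0.\tag{3.1}$$
Replacing $x$ by $x+t\xi$ replaces $b$ by $b-ta$. We say that $\omega\ne0$ has *rank one* if $a\wedge b=0$. It is then described by a *flag* $(y,\Pi)$ with $y\in\ell\subset\Pi$. Here $y$ is the point, possibly at infinity, where $b$ vanishes, and $\Pi$ is the hyperplane annihilated by $a$ and $b$.

The lines through a point form its *star*. The lines through $y$ in $\Pi$ form the *pencil* of the flag. A covector with flag $(y,\Pi)$ annihilates another pencil $(\tilde y,\tilde\Pi)$ through $\ell$ if and only if $y=\tilde y$ or $\Pi=\tilde\Pi$.

On covectors of rank one, the contact form of $\mathbb PT^*\mathcal L$ is the pullback of the contact form of the flag variety. Counting dimensions, we see that a smooth hypersurface in $\mathcal L$ with conormal of rank one is a union of pencils. Their flags fill a Legendre submanifold of dimension $m$. These are the coisotropic hypersurfaces of [GKZ94]. Two examples are the set $\mathcal T_S$ of tangent lines of a hypersurface $S$, with flags $(y,T_yS)$, and the set $\mathcal S_B$ of lines meeting a variety $B$ of codimension two.

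Off the fold, the *reflected covector* $\omega^*$ is defined by $(\pi\sigma)^*\omega^*=\pi^*\omega$. Let a prime denote the component tangent to $\Gamma$. From
$$d(\sigma\xi)=\sigma\,d\xi-2(\xi\cdot d\nu)\nu-2\eta\,d\nu$$
we obtain
$$b^*=\sigma b,\qquad (a^*)'=a'+2Ww,\qquad w=\eta b-(b\cdot\nu)\xi.\tag{3.2}$$
Note that $w$ is tangent. If $\omega^*$ has rank one, then
$$(a'+2Ww)\wedge b'=0.\tag{3.3}$$

The calculation in the next lemma is the one behind Berger's theorem on caustics [B95].

**Lemma 3.1.** *Let $S$ and $\Gamma$ be mirrors or leaves of mirrors. Consider a smooth germ of $\mathcal T_S$ at a line which meets $\Gamma$ transversally, away from its point of contact with $S$. Suppose the reflected conormal has rank one. Then for $x\in\Gamma$ the germ $S^*\cap x^\perp$ lies in a quadric of $x^\perp$, and $S$ is algebraic.*

*Proof.* Here $b\neq0$ is normal to $S$ and $a$ is parallel to $b$. So (3.3) gives $Ww=\mu b'$ for a scalar $\mu$. Keep $x$ fixed and let the tangent hyperplane of $S$ vary through $x$. Then $\xi\cdot b=\xi\cdot db=0$.

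If $b\cdot\nu\equiv0$, the section lies in a hyperplane of $x^\perp$. Otherwise normalize so that $b\cdot\nu=\eta=1$. Then $w=b'-\xi'$, and hence
$$\xi'=(1-\mu W^{-1})b',\qquad 1+b'\cdot(1-\mu W^{-1})b'=0.$$
Differentiation, with $\xi'\cdot db'=0$, gives $(b'\cdot W^{-1}b')\,d\mu=0$. Whichever factor vanishes, $b$ satisfies a nontrivial quadratic equation. Lying in a quadric is a closed condition, so this holds for all $x$.

Let $(y,\Pi)$ be the flag at the base point. For large $d$ there is a nonzero polynomial of degree at most $d$ whose restriction $g$ to $S^*$ vanishes to order greater than $2d$ at $\Pi$. Indeed, there are of order $d^{m+1}$ coefficients and $O(d^m)$ conditions. By Bézout's theorem, $g$ vanishes on $S^*\cap x^\perp$ for $x\in\Gamma\cap\Pi$.

The tangent space of this section at $\Pi$ corresponds to the line $xy$. It varies with $x$, because $\Gamma\cap\Pi$ has dimension $m-1\ge1$ and is transversal to the line. A lowest homogeneous part of $g$ would thus be divisible by a varying linear form. Hence $g=0$, and $S^*$ and $S$ are algebraic. ∎

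**Lemma 3.2.** *Let $\mathcal D\subset\mathcal L$ be a smooth hypersurface germ, transversal to $\mathcal T_\Gamma$ at a regular tangent, with conormal $\omega$. Suppose that $\omega^*$ has rank one on $\pi^{-1}\mathcal D$ off the fold. Then $\omega$ has rank one on the fold. If $b'\ne0$ there, then $\omega^*$ extends regularly to the fold and equals $\omega$ on it.*

*Proof.* Set $\beta=b\cdot\nu$. On the fold $w=-\beta\xi$. Contraction of (3.3) with $\xi$ gives $\beta h(\xi)b'=0$, where $h(\xi)\ne0$. If $b=0$ there is nothing to prove.

The kernel of $d\pi$ is tangent to the smooth hypersurface $\pi^{-1}\mathcal D$. Differentiation along it gives
$$\dot x=\xi,\quad\dot\xi=\dot a=0,\quad\dot b=-a,\quad\dot\nu=W\xi,\quad\dot\eta=h(\xi).$$

Suppose $b'=0$ and $\beta\ne0$. The derivative of $b'$ is $-a'-\beta W\xi$, so the derivative of (3.3) gives
$$0=(a'-2\beta W\xi)\wedge(a'+\beta W\xi)=3\beta\,a'\wedge W\xi.$$
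Contraction with $\xi$ shows that $a'=0$. Thus $a$ and $b$ are both parallel to $\nu$.

Suppose $b'\ne0$ and $\beta=0$. Then $a'+2Ww=\mu b'$ with $\mu$ regular. The scalar product with $\xi$ is
$$-\eta\,a\cdot\nu+2w\cdot W\xi'=-\mu\eta\beta.$$
On the fold we have $w=0$ and $\dot w=h(\xi)b-(b\cdot W\xi-a\cdot\nu)\xi$. So $\dot w\cdot W\xi=h(\xi)\,a\cdot\nu$, and differentiation of the last display yields $a\cdot\nu=0$. Thus $a=\mu b$ on the fold. Since $a^*=\mu b^*$ and $b^*=\sigma b$, the last assertion follows. ∎

## 4. Line complexes and algebraic end mirrors

### 4.1 The graph of a mirror

A *complex* is an irreducible algebraic hypersurface $\mathcal D\subset\mathcal L$. Its equation is a form $\Phi_{\mathcal D}(x,\xi)$ in the Plücker coordinates. The following complexes are called *special*:

- $\mathcal T_S$, where $S$ is an algebraic mirror;
- $\mathcal S_B$, where $B\subset\mathbb P^n$ is irreducible of codimension two;
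- $\mathcal N_o=\{|(x-o)\wedge\xi|^2=0\}$, where $o\in\mathbb R^n$. This consists of the lines tangent to the cone $|x-o|^2=0$.

Squares of lengths are here understood bilinearly.

Fix a mirror $\Gamma$. We form a graph whose nodes are the complexes. An *edge* is an irreducible form $g\in F_\Gamma[\xi]$, up to a factor, other than the equation of the fold. It starts at $\mathcal D$ if it divides $\Phi_{\mathcal D}(x,\cdot)$. Its reverse is $g\circ\sigma$, and it ends where its reverse starts.

Since $\pi$ is a local isomorphism off the fold, $g$ is a simple factor of $\Phi_{\mathcal D}$, and its lines are dense in $\mathcal D$. For transcendental $\Gamma$ the lines of an edge may instead be dense in $\mathcal L$. We then let the edge start at an extra node $*$, counted as nonspecial.

If $\Gamma$ is algebraic and $\mathcal D$ is neither $\mathcal T_\Gamma$ nor of the form $\mathcal S_B$, then a generic line of $\mathcal D$ meets $\Gamma$ in $\deg\Gamma$ distinct points. Each of them is generic on $\Gamma$ and belongs to an edge.

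**Lemma 4.1.** *At a special complex there starts at most one edge, except that $\mathcal N_o$ may have two complex conjugate edges.*

*Proof.* The cone over $B$ from $x$ is irreducible. The form $|(x-o)\wedge\xi|^2$ is real and semidefinite of rank $m\ge2$, so it is irreducible or has two conjugate factors.

For $\mathcal T_S$ it suffices to show that $S^*\cap x^\perp$ is irreducible over $F_\Gamma$. For transcendental $\Gamma$ this is Bertini's theorem.

Let $\Gamma$ be algebraic, and consider the section on a resolution of $S^*$. It is connected, since $m\ge2$. Suppose it has a singular point $u=u(x)$ for generic $x\in\Gamma$. In homogeneous coordinates $x\cdot u=x\cdot du=0$. Hence $u\cdot dx=0$, so $u=T_x\Gamma$. When $S\ne\Gamma$ the section is therefore smooth and irreducible.

When $S=\Gamma$, the only singularity is one ordinary double point, and irreducibility follows if $m\ge3$. If $\Gamma$ is a quadric, $\mathcal T_\Gamma$ has no edges.

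There remains the case where $m=2$ and $S=\Gamma$ is not a quadric, so that $\Gamma$ and $\Gamma^*$ are not ruled. Suppose the section splits over $F_\Gamma$ as $C_x+C'_x$. Then $C_x\cdot C'_x=1$. Neither curve is a line, so each determines $x$, and both families have two parameters. A member of each family then passes through two general points, and these two members are distinct. This contradicts the intersection number $1$. ∎

We shall consider walks in the graph, subject to the following rules. Every edge is permitted as the first step. Afterwards every edge is permitted, except possibly the reverse of the last one. From a nonspecial node at least one step is permitted.

**Lemma 4.2.** *Let $\mathcal D$ be a complex and $j\ge1$, with $j=1$ if $\Gamma$ is transcendental. Either there is a permitted walk of length $j$ from $\mathcal D$ whose nodes after the first are nonspecial, or the connected component of $\mathcal D$ is a finite set of complexes containing a special one.*

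*Proof.* Suppose there is no such walk. Stop each permitted walk at its first special node after the start. This happens within $j$ steps, so only finitely many nodes are visited, and one of them is special. The visited set contains all neighbors of the start and of its nonspecial members. By Lemma 4.1, its union with its complex conjugate also contains all neighbors of the special members. ∎

### 4.2 Finite components

**Proposition 4.3.** *Suppose a finite component consists of complexes and contains a special complex $\mathcal D$. Then all its nodes are special. If $\mathcal D=\mathcal T_S$, then $S$ and $\Gamma$ are confocal quadrics, possibly equal.*

*Proof.* Let $I$ be the product of the equations of the nodes. The forms $I(x,\xi)$ and $I(x,\sigma\xi)$ have the same factors over $F_\Gamma$. The order of $I$ along the fold is even, since $I\circ\tau=I$. Comparison of the leading coefficients gives
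$$I(x,\xi)=I(x,\sigma\xi),\qquad x\in\Gamma.\tag{4.1}$$

*Step 1. If $\mathcal D\ne\mathcal T_\Gamma$ contains a regular tangent, then its edges are loops, and the component is $\{\mathcal D\}$.*

The map $T$ permutes the finitely many local branches of $\{I=0\}$ in $P$. By Lemma 2.2 it fixes each of them. So a branch $D$ of $\pi^{-1}\mathcal D$ satisfies $\sigma D=\tau D\subset\pi^{-1}\mathcal D$.

This branch cannot have the form $\{x\in B\}$ with $B$ a divisor of $\Gamma$, because such a branch is fixed by $\sigma$ but not by $\tau$. Hence it belongs to an edge, which is a loop. Lemma 4.1 gives the claim.

*Step 2. The case where $\Gamma$ is not a quadric.*

Write $I=\eta^{2e}(I_0(x,\xi')+O(\eta^2))$. Along a nearly tangent line the signed distance to $\Gamma$ is $\eta t+ht^2/2+(Xh)t^3/6+\cdots$. Let $t$ be the parameter of the second intersection point, and $\eta^+$ the value of $\eta$ there. Then
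$$-\eta=\tfrac12ht+\tfrac16(Xh)t^2+O(t^3),\qquad \eta^+=\tfrac12ht+\tfrac13(Xh)t^2+O(t^3).$$
So $\eta^3/h$ is preserved up to sign and a relative error $O(t^2)$; this is Lazutkin's invariant [L73]. Meanwhile $(x,\xi')$ follows the geodesic flow for the time $t$, up to $O(t^2)$. It follows that
$$X(I_0^3h^{2e})=0.$$

Every irreducible factor $g$ of $I_0^3h^{2e}$ therefore divides $Xg$. If $g$ divides $h$, it also divides $Xh$, contrary to Definition 2.1. Thus $e=0$, so that $\mathcal D\ne\mathcal T_\Gamma$, and $I_0$ is prime to $h$.

Since $m\ge2$, the form $\Phi_{\mathcal D}(x,\cdot)$ has zeros among the tangent directions. We have just seen that they are not all asymptotic, so Step 1 applies.

*Step 3. The case where $\Gamma=\{Q=0\}$ is a quadric.*

The node $\mathcal T_\Gamma$ is isolated. We may therefore assume that $\mathcal D\ne\mathcal T_\Gamma$ and that $\mathcal D$ contains no regular tangent. Let $B_0\subset\Gamma$ be the divisor where the tangent hyperplane is isotropic.

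Let $\Pi_0$ be a principal 2-plane of $\Gamma$, containing the axis if $\Gamma$ is a paraboloid. Its lines are reflected within $\Pi_0$, in a smooth conic. If a complex contains all these lines, so do its neighbors.

If $\mathcal D$ does not contain them all, then $I$ restricts to a nonzero integral of the billiard in the conic. The Poncelet map has infinite order for a very general caustic, so $I^2/(\xi\cdot\xi)^{\deg I}$ depends only on the caustic. Consequently:

> (P) If $\mathcal D$ does not contain all lines of $\Pi_0$, then its lines in $\Pi_0$ lie in finitely many members of the pencil of dual conics confocal with $\Gamma\cap\Pi_0$.

We distinguish three cases.

(a) Let $\mathcal D=\mathcal S_B$. If $B\not\subset\Gamma$, the tangents from a general $y\in B$ touch $\Gamma$ along a polar section that moves with $y$. Some of them are then regular. There are also regular tangents if $B\subset\Gamma$ and $B\not\subset B_0$. So $B$ is a component of $B_0$.

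The set $B\cap\Pi_0$ is then finite and nonempty. By (P), each of its points is a focus or a circular point, and it lies on the conic. This is possible only for the circular points of a circle and for the point at infinity of a parabola. This excludes central quadrics other than spheres. For a sphere, $\mathcal D=\{\xi\cdot\xi=0\}$, which is invariant.

For a paraboloid $2x_n=\sum_{i<n}c_ix_i^2$, the finite part of $B_0$ is given by $\sum c_i^2x_i^2=-1$. It is irreducible and has finite points in $\Pi_0$, so it is excluded. A component at infinity requires a common factor of $\sum c_ix_i^2$ and $\sum c_i^2x_i^2$. Then all $c_i$ are equal.

In that case $\sigma$ takes the axis direction $e_n$ to the direction of $x-o$, where $o$ is the focus. So the component of $\mathcal D$ consists of $\mathcal N_o$ and the factors of $|\xi\wedge e_n|^2$. The latter are of the form $\mathcal S_B$, with $B$ at infinity.

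(b) Let $\mathcal D=\mathcal T_S$, with $S$ not a quadric. For generic $y\in S$, we have $y\notin\Gamma$ and $T_yS$ is not tangent to $\Gamma$. The lines through $y$ in $T_yS$ that are tangent to $\Gamma$ form a hypersurface in the pencil. By Definition 2.1 they do not in general lie in $S$. As $y$ varies they thus form a family of dimension $2m-2$.

None of them is regular, so their points of contact $x$ lie in $B_0$. By dimension, the family is then a union of pencils $(x,T_x\Gamma)$. The covector with flag $(y,T_yS)$ annihilates the family. Hence $y=x$ or $T_yS=T_x\Gamma$, a contradiction.

(c) Let $\mathcal D$ consist of the tangents of $\{Q'=0\}$, which is either a quadric mirror $S$ or the cone $|x-o|^2=0$. For generic $x\in\Gamma$, the quadratic form $\Phi_{\mathcal D}(x,\cdot)$ is nondegenerate on $T_x\Gamma$, and its zeros there are asymptotic. So every line on $\Gamma$ belongs to $\mathcal D$.

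These lines span the tangent spaces of $\Gamma$. Hence the divisor of $Q'$ on $\Gamma$ has no reduced component, and
$$Q'=cQ+l^2$$
with $l$ linear in the homogeneous coordinates.

For the cone, this says that $\Gamma$ has the equation $|x-o|^2=l(x)^2$, with $l$ real. It is a sphere with center $o$ or a quadric of revolution with focus $o$. By the focal property, the component consists of $\mathcal N_o$ and $\mathcal N_{o'}$, with $o'$ the other real focus, or it is the one found in (a).

For a mirror $S$, the tangents of $\Gamma$ along $l=0$ belong to $\mathcal D$, so this section lies in $B_0$. Thus all tangent hyperplanes of $\Gamma$ through the pole of $l$ are isotropic. The dual equation of $\Gamma$ is therefore, modulo $J$, a product of two linear forms, one of which is that pole. So $\Gamma$ is a quadric of revolution with the pole on its axis, and $S$ has the same axis.

By (P) the meridians of $S$ and $\Gamma$ are confocal. They are tangent at all their common points. Distinct confocal conics other than circles have transversal intersections, so $S$ and $\Gamma$ are concentric spheres. Then $\mathcal D$ is invariant.

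*Step 4. The last assertion.*

It remains to consider $\mathcal T_S$ with $S\ne\Gamma$, when its edge is a loop. The section $S^*\cap x^\perp$ is reduced and irreducible by the proof of Lemma 4.1. It lies in a quadric by Lemma 3.1. So $S$ is a quadric; let $C$ be its dual equation.

The cone $C|_{x^\perp}=0$ is invariant under $\sigma$. For $u=T_x\Gamma$ this means that $(C+\mu J)(u,v)=0$ for all $v\in x^\perp$, with some $\mu=\mu(x)$. Take $v=u$ and differentiate, using $du\in x^\perp$. We get $J(u)\,d\mu=0$. Hence $\mu$ is constant, and $\Gamma^*$ is the quadric $C+\mu J=0$. ∎

### 4.3 The induction step

A *run* is a maximal string of consecutive indices among $2,\dots,k-1$ with the same algebraic mirror, or a single such index with a transcendental mirror.

**Proposition 4.4.** *The induction step for Theorem 2.4 holds when $\Gamma_1$ and $\Gamma_k$ are algebraic.*

*Proof.* Let $M_1$ and $M_k$ be the splitting fields over $E$ of $\ell_1\cap\Gamma_1$ and $\ell_{k-1}\cap\Gamma_k$. By induction, their groups are the symmetric groups on the points other than the adjacent vertex of the middle chain. We may assume that both groups are nontrivial, and that $\Gamma_1\ne\Gamma_2$ if $k=2$.

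It suffices to find a valuation of $E$ whose inertia is a transposition in $M_1$ and is trivial in $M_k$. For then $\operatorname{Gal}(M_1M_k/M_k)$ is a normal subgroup of the first symmetric group that contains a transposition. So it is the whole group, and $M_1,M_k$ are linearly disjoint.

Start from the valuation of $\mathbb C(\ell_1)$ given by $\mathcal T_{\Gamma_1}$, whose inertia is a transposition. Suppose it has been extended to $K_{2,i-1}$, unramified over $\mathcal T_{\Gamma_1}$ and over a complex $\mathcal D$ of lines $\ell_{i-1}$.

An edge of $\Gamma_i$ at $\mathcal D$ is a valuation of $K_i$, unramified over each complex at its ends. By the induction hypothesis, the two valuations have a common unramified extension to $K_{2,i}$. The only exception occurs inside a run, where the point $x_{i-1}$ is not among the conjugates of $x_i$. So the available steps obey the rules stated before Lemma 4.2.

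If the node $*$ is reached, the valuation is trivial on the field of the current line. It then has an unramified extension to $E$ which is trivial on the later $K_i$. It is unramified in $M_k$, and we are done.

If $\Gamma_1$ is a quadric, we first pass the initial runs on quadrics confocal with it. They differ from $\Gamma_1$, because the chain is reduced and $M_1\ne E$. By Chasles' theorem the walk remains at $\mathcal T_{\Gamma_1}$.

At the first other run, Lemma 4.2 and Proposition 4.3 give a walk ending at a nonspecial node. By the same results, each later run can be passed from a nonspecial node to a nonspecial node.

If there is no other run, the walk ends at $\mathcal T_{\Gamma_1}$. In that case $\Gamma_k\ne\Gamma_1$, since the chain is reduced.

In both cases the generic line of the final complex meets $\Gamma_k$ in distinct points. So the valuation is unramified in $M_k$. ∎

## 5. Cone fields and transcendental end mirrors

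### 5.1 Cone fields

The tangent lines of a transcendental mirror satisfy no algebraic equation, so we keep track of conormals instead.

A *cone field* is an irreducible subvariety $\mathcal C\subset\mathbb PT^*\mathcal L$ that dominates $\mathcal L$. We require it to contain the conormal bundle of a smooth formal hypersurface $\mathcal D$, defined over some extension of $\mathbb C$, whose base covector is generic in $\mathcal C$.

The cone field is *special* if one can take either $\mathcal D=\mathcal S_B$, with $B$ a smooth formal germ, or $\mathcal D=\mathcal T_\Lambda$, with $\Lambda$ a leaf of a transcendental mirror $S$. In the second case we write $\mathcal C=\mathcal C_S$.

For an algebraic mirror $\Gamma$ we again have a graph. Its nodes are the cone fields. The edges at $\mathcal C$ are the dominant components of its pullback to $\mathbb PT^*P$, and $\sigma$ reverses them.

**Lemma 5.1.** *Let $\Gamma$ be algebraic, and let $\mathcal C$ be nonspecial or of the form $\mathcal C_S$. For each $j\ge1$ there is a permitted walk of length $j$ from $\mathcal C$ to a nonspecial cone field.*

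*Proof.* A special cone field has at most one edge that is not a loop. For $\mathcal C_S$, the pullback is parametrized by the flags $(y,\Pi)$ together with $x\in\Gamma\cap\Pi$. Both $y$ and $\Pi$ are generic, so it is irreducible by Bertini's theorem.

For the other type, the part with $x\ne y$ is parametrized by the product of $\Gamma$ and the Zariski closure of the pairs $(y,T_yB)$. A component with $x=y$ occurs only when $B\subset\Gamma$, and it is a loop.

The proof of Lemma 4.2 thus applies. If the desired walk does not exist, the component of $\mathcal C$ is finite and contains a special node.

Near a general regular tangent, the union of its edges is invariant under $\sigma$ and $\tau$. By Lemma 2.2, each local branch is invariant under $T$. So all edges are loops, and $\mathcal C$ is special and invariant. For $\mathcal C=\mathcal C_S$ this contradicts Lemma 3.1. ∎

For a transcendental mirror $\Gamma$, the fields $\mathbb C(\mathcal C)$ and $K_\Gamma$ have a unique free compositum over $\mathbb C(\ell)$. The locus of the reflected covector is a cone field $\mathcal C'$.

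**Lemma 5.2.** *Let $\Gamma$ be transcendental. If $\mathcal C$ is nonspecial or of the form $\mathcal C_S$, then $\mathcal C'$ is nonspecial.*

*Proof.* For $\mathcal C_S$, Lemma 3.1 shows that $\mathcal C'$ does not have rank one. Let $\mathcal C$ be nonspecial, and suppose that $\mathcal C'$ has rank one. We show that $\mathcal C'=\mathcal C$.

Choose a free compositum over $\mathbb C(\ell)$ of $\mathbb C(\mathcal C)$ and the residue field of the fold. Over an extension field it gives a hypersurface $\mathcal D$ belonging to $\mathcal C$, and a leaf $\Lambda$ of $\Gamma$ for which the base line is a regular tangent at a point $x$.

Since $\mathcal C\ne\mathcal C_\Gamma$, the hypersurfaces $\mathcal D$ and $\mathcal T_\Lambda$ are transversal. Let $D=\pi^{-1}\mathcal D$. Its base point is generic in a component of the divisor $\eta=0$ of the fibre product of $\mathcal C$ and $P$, and $\eta\not\equiv0$ on $D$. So $D$ is Zariski dense in the dominant component of that fibre product. By Lemma 3.2, $\mathcal C$ has rank one. Let $(y,\Pi)$ be its flag.

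We claim that $y\ne x$ and $\Pi\ne T_x\Lambda$. The two equalities cannot both hold, by transversality.

Suppose $\Pi=T_x\Lambda$ and $y\ne x$. As $\ell$ runs through the pencil at $x$, the point $y$ describes at least a hypersurface in $\Pi$. A generic line in $\Pi$ meets it. Since $\Pi$ is generic and $\mathcal C$ is a union of pencils, $\Pi$ is a generic hyperplane through a generic line. It is thus transcendental over $\mathbb C(\ell)$, and cannot belong to both factors of a free compositum.

Suppose $y=x$ and $\Pi\ne T_x\Lambda$. As $\ell$ runs through the same pencil, infinitely many hyperplanes $\Pi$ occur. A generic line through $x$ lies in one of them. Since $x$ is generic in space, $y$ is transcendental over $\mathbb C(\ell)$, and we have the same contradiction.

The claim shows that $b'\ne0$, and that the pencils in $\mathcal D$ are transversal to $\mathcal T_\Lambda$. So the fold in $D$ is mapped submersively onto the Legendre manifold $\mathfrak L$ of flags of $\mathcal D$.

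By Lemma 3.2, the flag of $\omega^*$ is a regular map on $D$ which agrees with this submersion on the fold. It annihilates the contact form, so its rank is at most $m$. It therefore has constant rank $m$ and image $\mathfrak L$. Thus $\mathcal D$ is reflected onto itself. Since $D$ is dense, $\mathcal C'=\mathcal C$. ∎

### 5.2 The induction step

**Proposition 5.3.** *The induction step for Theorem 2.4 holds when $k\ge3$ and $\Gamma_1,\Gamma_k$ are transcendental.*

*Proof.* Set $E_1=EK_1$ and $E_k=EK_k$. By induction, both are free composita. It suffices to show that they are algebraically independent over $E$.

*Step 1. Choice of a valuation.*

Let $\kappa\supset\mathbb C(\ell_1)$ be the residue field of the fold of $K_1$. Any free compositum $\kappa'$ of $\kappa$ and $E$ is the residue field of an unramified extension of the fold valuation to $E_1$, trivial on $E$. Let $\hat E_1$ be the completion.

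The involution $\tau$ extends to $\hat E_1$, fixing $E$. The completion of $K_1$ is algebraically independent of $E$ over $\mathbb C(\ell_1)$, because its residue field is. By Lemma 2.3, $E_1$ and $\tau E_1$ are therefore algebraically independent over $E$. For the algebraic closures this gives
$$\overline{E_1}\cap\overline{\tau E_1}=\overline E.\tag{5.1}$$

Choose a uniformizer $\zeta$ with $\tau\zeta=-\zeta$, and set $\rho=\zeta^2$. Let $R$ be the subring of the valuation ring fixed by $\tau$. It contains $E$, and has uniformizer $\rho$ and residue field $\kappa'$.

The coordinate derivations of $\ell_1$ commute with $\tau$ and have at most simple poles in $\zeta$. So they preserve $R$. Moreover $d\rho\not\equiv0$ modulo $\rho$, since $\rho$ vanishes to order exactly two on the fold. The same holds for the coordinates of $\ell_2,\dots,\ell_{k-1}$, because the Jacobians lie in $E$.

Taylor expansion modulo $\rho$ turns $\rho$ into the equation of a smooth formal hypersurface $\mathcal D_i$ of lines $\ell_i$, over $\kappa'$. Every algebraic identity between its Taylor coefficients holds along all of $\mathcal D_i$. Here $\mathcal D_1$ consists of the tangents of a leaf of $\Gamma_1$, and $\mathcal D_i$ is the reflection of $\mathcal D_{i-1}$ in a leaf of $\Gamma_i$. We obtain cone fields
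$$\mathcal C_1=\mathcal C_{\Gamma_1},\ \mathcal C_2,\ \dots,\ \mathcal C_{k-1}.$$

We now build $\kappa'$ one vertex at a time. By the induction hypothesis, any point of $\ell_{i-1}\cap\Gamma_i$ may be used at an algebraic mirror, except $x_{i-1}$ inside a run. Lemmas 5.1 and 5.2 show that *$\kappa'$ can be chosen so that $\mathcal C_{k-1}$ is nonspecial.*

*Step 2. Dependence makes $\rho$ a square.*

Let $M$ be a free compositum of $\hat E_1$ and $E_1E_k$ over $E_1$, with the derivations extended. Suppose that $\zeta\notin\operatorname{Frac}(R)E_k$. Then $\tau$ extends to an automorphism of $M$ fixing $E_k$.

A finite tuple in $E_k$ has the same transcendence degree over $\hat E_1$ as over $E_1$. Applying $\tau$, we find the same degree over $\tau E_1$. Its locus over the algebraic closure of $\hat E_1$ is therefore defined over both $\overline{E_1}$ and $\overline{\tau E_1}$. By (5.1) it is defined over $\overline E$. This is the desired independence.

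It remains to exclude that $\zeta\in\operatorname{Frac}(R)E_k$. With $F=F_{\Gamma_k}\subset K_k$, this would mean
$$\rho v^2=u^2,\qquad u,v\in R[F]\setminus\{0\}.\tag{5.2}$$

*Step 3. Motion of the last line about $x_k$.*

Extend the valuation of $\hat E_1$ to an absolute value on a complete algebraically closed field $C\supset M$. Let $(p,q)$ be the coordinates of $\ell_{k-1}$, and write $x_k=(q+tp,t)$. The commuting derivations
$$\delta_j=\partial_{p_j}-t\partial_{q_j},\qquad j=1,\dots,m,$$
move the line in the star of $x_k$, and annihilate $F$. If $|t|>1$ we divide them by $t$.

Since $\partial_p$ and $\partial_q$ preserve $R$, the series
$$\Theta g(s)=\sum_\alpha\frac{\delta^\alpha g}{\alpha!}\,s^\alpha,\qquad g\in R[F],$$
has bounded coefficients. So $\Theta$ is an injective homomorphism into the ring of analytic functions on the open unit polydisc in $C^m$. The coefficients of $\Theta\rho$ have absolute value at most $1$. We consider its reduction modulo the maximal ideal.

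Suppose the reduction is zero. Then $\mathcal D_{k-1}$ contains the star of a point $y$ of its base line, possibly at infinity. Its conormal has rank one, and $y$ is the point of the flag, so $y$ is rational over $\kappa'$. The inclusion of this star is an identity between Taylor coefficients, and therefore holds along the whole germ. Thus $\mathcal D_{k-1}$ is a union of stars, whose centers form a germ $B$ of dimension $m-1$. Then $\mathcal C_{k-1}$ is special, a contradiction.

Suppose the reduction is not zero. Since $|\Theta\rho(0)|<1$, Weierstrass preparation on a general line through $0$ gives a zero $s_0$ of $\Theta\rho$ in the polydisc. The homomorphism $\theta(g)=\Theta g(s_0)$ fixes $F$ and annihilates $\rho$. It therefore induces an embedding of $\kappa'$ in $C$.

Let $\partial_z$ be the derivations of $K_k$ that move $x_k$ at fixed $p$. They preserve $R[F]$. The map
$$g\mapsto\sum_\beta\Theta(\partial_z^\beta g)(s_0+s)\frac{r^\beta}{\beta!}$$
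is an injective homomorphism into the factorial ring $C[[s,r]]$. By (5.2), the image of $\rho$ is a square. It has no constant term, and hence no linear term.

So the nonzero covector $\theta(d\rho)$ annihilates all variations of the line through points of $\Gamma_k$. Referred to $x_k$, it has $b=0$ and $a'=0$. Thus it has rank one, and its flag is the generic flag $(x_k,T_{x_k}\Gamma_k)$ of $\Gamma_k$.

Since $\theta$ embeds $\kappa'$, and a cone field of rank one is a union of pencils, it follows that $\mathcal C_{k-1}=\mathcal C_{\Gamma_k}$. This again contradicts Step 1. ∎

This completes the proof of Theorem 2.4.

## 6. Periodic trajectories and spectral asymptotics

### 6.1 Relations between reflections

For a chain, let $s_i$ be the Euclidean reflection in the tangent hyperplane at $x_i$, so that $\ell_i=s_i\ell_{i-1}$. We take the field $U$ algebraically closed.

We recall the double reflection theorem, see e.g. [DR11]. Let $\ell$ meet two confocal quadrics at points with tangent hyperplanes $u$ and $v$. Let $u'$ and $v'$ be the second tangent hyperplanes of the respective quadrics in the pencil spanned by $u,v$. Then $s_u\ell$ passes through the point of contact of $v'$, the line $s_v\ell$ passes through that of $u'$, and the two are reflected there into the same line.

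By Desargues' involution theorem, one involution of the pencil interchanges $u$ with $u'$, $v$ with $v'$, and the two isotropic members. So $(u,u')$ and $(v,v')$ have the same bisectors, and
$$s_vs_u=s_{u'}s_{v'}.\tag{6.1}$$

**Theorem 6.1.** *If a chain satisfies $\ell_k=\gamma\ell_0$ for a constant isometry $\gamma$, then $s_k\cdots s_1=1$ and $\gamma=1$.*

*Proof.* If $x_i=x_{i+1}$, then $s_i=s_{i+1}$, and both vertices can be deleted. By (6.1), adjacent reflections in distinct confocal quadrics can be interchanged. Neither operation changes $\ell_0$, $\ell_k$ or $s_k\cdots s_1$.

Make the chain as short as possible by these operations, and then bring equal quadrics together within each confocal string. The result is reduced. We show that it is empty.

Suppose not. Since $\mathbb C(\ell_0)=\mathbb C(\ell_k)$, the point $x_1=\ell_0\cap\ell_1$ is rational over $K_{2,k}$. By Theorem 2.4 this is impossible unless $\Gamma_1$ is a quadric.

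In that case let $j$ be maximal with $\Gamma_1=\dots=\Gamma_j$. Then $\ell_0$ is rational over the quadratic extension $K_j$ of $\mathbb C(\ell_j)$. By Theorem 2.4, the conjugation of $K_j$ extends to an automorphism fixing $K_{j+1,k}$. So it fixes $\ell_0$.

Near a regular tangent this says that $\pi T^j\tau=\pi T^j$. Hence $T^j\tau=\tau T^j$, that is, $T^{2j}=1$. This contradicts Lemma 2.2.

Thus $s_k\cdots s_1=1$. Then $\gamma$ fixes a generic line, so $\gamma=1$. ∎

### 6.2 Proofs of the main theorems

*Proof of Theorem A.* We first show that the Taylor series of $\Sigma$ at almost every point is a hyperplane or a mirror.

At a density point of $\{h=0\}$ it is a hyperplane. If $n=3$ and $h$ is indefinite, (H) says that $h$ and $Xh$ have no common zero, so it is a mirror.

In the other cases $h$ is irreducible over the fraction field of the real power series. A common factor then means that $h$ divides $Xh$, so that
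$$f_{ijk}=f_{ij}\vartheta_k+f_{jk}\vartheta_i+f_{ki}\vartheta_j$$
for some $\vartheta$. The compatibility conditions give $\partial_j\vartheta_i=\vartheta_i\vartheta_j+\mu f_{ij}$ and $\partial_j\mu=\mu\vartheta_j$ for a scalar $\mu$. This is a closed polynomial system, so $f$ converges. By the theorem of Maschke, Pick and Berwald (see [NS94], Ch. II), a nondegenerate hypersurface whose cubic form is divisible by $h$ lies in a quadric.

It is standard that the trajectories with a tangential reflection, or with infinitely many reflections in finite time, have measure zero [SV97]. The same holds for those having a reflection point in a given null set of $\Sigma$, since the billiard map is a local diffeomorphism at transversal reflections.

Suppose that the periodic trajectories have positive measure. For some $k$ we can then choose a density point of the set of trajectories that close after $k$ transversal reflections. We can also arrange that the germs at its reflection points are hyperplanes or mirrors.

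The return map on nearby lines is smooth and equals the identity on a set of density one. Its Taylor series is therefore the identity. So we have $\ell_k=\ell_0$ as formal power series in $\ell_0$. Let $U$ be the algebraic closure of their fraction field.

At the hyperplanes the reflections $s_i$ are constant. Moving these factors to the left, we obtain
$$s_k\cdots s_1=\gamma\,s'_{k'}\cdots s'_1.$$
Here $\gamma$ is a constant real isometry. The $s_i'$ belong to a chain on isometric images of the remaining mirrors, leading from $\ell_0$ to $\gamma^{-1}\ell_0$. By Theorem 6.1, $s_k\cdots s_1=1$.

On the chosen periodic trajectory, however, this product translates the line $\ell_0$ by the length of the trajectory. That length is positive, and we have a contradiction. ∎

*Proof of Theorem B.* Ivrii's theorem [I80] states that (1.1) holds for a smooth bounded domain whenever the periodic billiard trajectories have measure zero. For lower order terms and general regular boundary conditions see [SV97], Sect. 1.6; cf. also [H85], Sect. 29.3. Theorem A verifies the hypothesis. ∎

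**Remark 6.2.** Suppose (H) fails. At a density point of the set where $h$ has a given rank less than $m$, the Taylor series of $\Sigma$ has a Gauss map of constant rank, whose fibres are linear. For $n=3$, at a density point of the set of hyperbolic points with contact of order at least three, a real linear factor of $h$ divides $Xh$ identically. The corresponding asymptotic curves are then geodesics, hence lines.

In both cases a real line has contact of infinite order. A counterexample to the conjectures of Ivrii or Weyl in dimension $n\ge3$ must therefore have a boundary that is curved and formally ruled on a set of positive measure.

**Remark 6.3.** Theorem B assumes that $\Sigma_+$ and $\Sigma_-$ do not meet. For the mixed problem of [G11], where they do meet, Theorem A supplies the dynamical hypothesis. The analysis of the wave equation near the interface is not carried out here.
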